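\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}

\title{Smooth extremal black holes made from the anti-de Sitter vacuum\\ and the third law of black hole thermodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an exactly extremal Reissner--Nordstr\"om--AdS black hole can be made out of empty anti-de Sitter space by driving a charged scalar field from the conformal boundary for a finite time. The field has the conformal mass and a sufficiently large charge. The solution is $C^\infty$ and is constructed on the whole causal past of the boundary. It is exactly $AdS_4$ at early times and exactly extremal, from the horizon to infinity, at late times. In between, its apparent horizon can be made exactly Schwarzschild--AdS for any prescribed time. More generally, it can pass through any finite list of black holes of increasing mass and area and nonnegative charge, extremal or not.

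If the field is driven from a wall of finite radius, the same holds for every cosmological constant and every scalar mass, including zero. Earlier scalar field counterexamples to the third law start from Cauchy data whose past is not controlled. Ours are produced from the vacuum by an operation of finite duration.
\end{abstract}

\section{Introduction}

Bardeen, Carter and Hawking conceived the third law of black hole thermodynamics as a limit on what an experimenter can do. Israel later recast it as a statement about solutions of the field equations. The two versions may be paraphrased as follows.

\medskip
\noindent\emph{\textbf{Operational form [BCH73].} No finite sequence of operations lowers the surface gravity of a black hole to zero.}

\medskip
\noindent\emph{\textbf{Dynamical form [Isr86].} If the fields stay regular and the weak energy condition holds near the apparent horizon, a subextremal black hole does not reach extremality in finite advanced time.}

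\medskip
Kehle and Unger [KU22] disproved the dynamical form for a charged scalar field with $\Lambda=0$, using $C^k$ characteristic gluing. Marin [Mar24] adapted their argument to $\Lambda\neq0$ and stated a $C^k$ counterexample in anti-de Sitter space. Gadioux, Reall and Santos [GRS25] studied the gluing numerically for both signs of $\Lambda$, and Tapia del Moral [Tap26] gave uncharged $C^k$ counterexamples for $\Lambda>0$. For $\Lambda=0$, Lee [Lee26] proved that gluing to an extremal horizon of mass $M$ is possible at every finite order exactly when the charge $q$ and mass $m$ of the field satisfy $(q^2-m^2)M^2>1/4$. Related work treats the BTZ black hole [MRS26], vacuum gravity [CGRS26, Czi26], and weakly charged matter, for which a third law does hold [Rea24].

These scalar field constructions yield Cauchy data in which finely tuned matter is already in place. The solution is continued to the past for a short time only. This leaves open whether the data could ever be prepared, or whether they must emerge from a white hole or a singularity. For Vlasov matter with $\Lambda=0$, Kehle and Unger [KU24] do construct smooth collapsing solutions that disperse towards the past. A scalar field is harder to control, because it scatters off the geometry. In anti-de Sitter space the question has a precise form, since the natural operations are boundary sources: \emph{can a source of finite duration turn the vacuum into a subextremal and then an exactly extremal black hole?}

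We show that it can. The full statement is Theorem \ref{main}. It goes beyond the scalar field results above in three ways.
\begin{itemize}
\item The solution is smooth and global. It contains the entire causal past of the boundary, and it is exactly the vacuum before the source is switched on.
\item For the conformal mass it extends smoothly to the conformal boundary, and the source has compact support there. With a wall at finite radius, all $\Lambda$ and $m$ are allowed.
\item Any finite increasing list of horizons can be prescribed, together with the time spent at each. One black hole can thus reach zero surface gravity as many times as we like.
\end{itemize}
We need $q$ to be large, as in [KU22], and we do not reach a sharp threshold such as Lee's.

The proof does not use characteristic gluing. We place high-frequency pulses on a spacelike curve and solve backwards in time. To leading order the pulses are the charged null dust of [BV70], with its turning points [Ori91] kept inside the black hole. Our estimate for the backward evolution loses a factor $\exp(C\sqrt q)$, which no expansion of fixed order can absorb. We therefore build pulses with error $\exp(-q^{2/3})$, by a truncated iteration in the spirit of Neishtadt [Nei84]. The small wave that remains is removed by solving sideways from the center. The sideways method comes from one-dimensional control theory [Cir69, Li10], and at the center we use Christodoulou's averaged variables [Chr86]. A perturbative preparation of scalar waves by AdS boundary sources appears in [LoY26].

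\section{Spherically symmetric equations with a cosmological constant}

Let $q>0$, $D=\nabla+iqA$ and $F=dA$. The Einstein--Maxwell--charged scalar field system is
\begin{equation}\label{sys}
\mathrm{Ein}(g)+\Lambda g=2T,\qquad \nabla^\mu F_{\mu\nu}=q\Im(\bar\phi D_\nu\phi),\qquad D^\mu D_\mu\phi=m^2\phi,
\end{equation}
where
\[
T_{\mu\nu}=F_{\mu\alpha}F_\nu{}^\alpha-\tfrac14g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta}+\Re(D_\mu\phi\overline{D_\nu\phi})-\tfrac12g_{\mu\nu}\big(D^\alpha\phi\overline{D_\alpha\phi}+m^2|\phi|^2\big).
\]
We use an advanced time $v$ and the area radius $r$, and we write the potential as $A\,dv$:
\[
g=-e^\beta U\,dv^2+2e^\beta dv\,dr+r^2g_{S^2},\qquad f:=|\nabla r|^2=e^{-\beta}U,\qquad \psi:=r\phi .
\]
The field $L=\pa_v+\frac12U\pa_r$ is outgoing and null. Define $\varpi$ by $f=1-2\varpi/r+Q^2/r^2-\Lambda r^2/3$, where $Q$ is the enclosed charge. The standard reduced equations (compare [Kom13, KU22] in double null gauge) are
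\begin{gather}
\beta_r=r|\phi_r|^2,\quad Q_r=q\Im(\bar\psi\psi_r),\quad A_r=-\frac{e^\beta Q}{r^2},\quad (rU)_r=e^\beta\Big(1-\frac{Q^2}{r^2}-\Lambda r^2-m^2|\psi|^2\Big),\label{r1}\\
(D_v\pa_r+\pa_rD_v)\psi+(U\psi_r)_r=(U_r/r+m^2e^\beta)\psi,\label{r2}\\
LQ=-q\Im(\bar\psi D_L\psi),\qquad L\varpi=e^{-\beta}r^2|D_L\phi|^2+\tfrac12m^2|\psi|^2Lr+Q\,LQ/r.\label{r3}
\end{gather}

\begin{lemma}\label{prop}
Suppose that \eqref{r1} and \eqref{r2} hold for $r>0$, and that \eqref{r3} holds at one point of each cone $v=\mathrm{const}$, or in the limit $r\to0$ with $\beta$ bounded. Then \eqref{sys} holds.
\end{lemma}
\begin{proof}
Equation \eqref{r2} is the Klein--Gordon equation, so the current is conserved. The defect in the first equation of \eqref{r3} is therefore independent of $r$, and vanishes. Hence $\mathbb E=\mathrm{Ein}+\Lambda g-2T$ is divergence free. By \eqref{r1}, $\mathbb E(\pa_r,\pa_r)=\mathbb E(\pa_r,L)=0$. The $\pa_r$ component of $\operatorname{div}\mathbb E=0$ shows that the angular part of $\mathbb E$ vanishes. The $L$ component then gives $\pa_r(r^2\mathbb E(L,L))=0$. The defect in the second equation of \eqref{r3} is $\frac12e^{-\beta}r^2\mathbb E(L,L)$, so $\mathbb E=0$.
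\end{proof}

To reach infinity, set
\[
x=1/r,\qquad h=\psi_x,\qquad p=D_L\psi,\qquad c=-\Lambda/3,\qquad \nu=m^2+2c,\qquad M=\varpi+\frac{c|\psi|^2}{2x}.
\]
The mass $M$ is renormalized as in [HW13]. Put also
\[
y=1-2Mx+Q^2x^2+c|\psi|^2,\qquad S=2Mx-2Q^2x^2-(m^2+c)|\psi|^2,\qquad W=x^2U=e^\beta(c+x^2y).
\]
Then $L=\pa_v-\frac12W\pa_x$, and $\pa_x$ is future directed and ingoing. Equations \eqref{r1} become the \emph{radial equations} for $Z=(\psi,M,Q,\beta,A)$:
\begin{equation}\label{rad}
\begin{gathered}
\psi_x=h,\qquad Q_x=q\Im(\bar\psi h),\qquad \beta_x=-x|\psi+xh|^2,\qquad A_x=e^\beta Q,\\
M_x=-\tfrac c2|h|^2-\tfrac y2|\psi+xh|^2-\tfrac{\nu}{2x^2}|\psi|^2+xQQ_x.
\end{gathered}
\end{equation}
They imply $W_x=e^\beta x(2y-S)$ and $U_r/r+m^2e^\beta=e^\beta(x^2S+\nu)$. Thus \eqref{r2} becomes the \emph{transport equation}
\begin{equation}\label{tr}
(L+iqA)h=G(Z,h):=\tfrac12e^\beta\big[x(2y-S)h-(S+\nu x^{-2}+iqQ)\psi\big],
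\end{equation}
and \eqref{r3} becomes the \emph{constraints}
\begin{equation}\label{con}
LQ=-q\Im(\bar\psi p),\qquad LM=e^{-\beta}|p|^2-xy\Re(\bar\psi p)+\tfrac14W(y+\nu x^{-2})|\psi|^2+xQ\,LQ .
\end{equation}
For the conformal mass $m^2=2\Lambda/3$ we have $\nu=0$, and these equations are regular across $x=0$.

\section{Extremality and black hole histories}

We treat two settings together. In each, $\mathcal B=\{r=R\}$ is the boundary from which the field is driven, and $x_R=1/R$.
\begin{itemize}
\item[(I)] \emph{Conformal boundary:} $\Lambda<0$, $m^2=2\Lambda/3$ and $R=\infty$.
\item[(II)] \emph{Wall:} $\Lambda,m^2\in\mathbb R$ are arbitrary, $0<R<\infty$ and $\Lambda R^2<3$.
\end{itemize}
The light crossing time of the vacuum is
\[
\tau_0=2\int_0^R\frac{dr}{1-\Lambda r^2/3}.
\]
In setting (I) it equals $\pi\sqrt{-3/\Lambda}$.

A \emph{state} is a pair $s=(M,Q)$ of constants. It stands for the Reissner--Nordstr\"om--(A)dS solution with $\psi=\beta=0$, $A=Qx$ and
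\[
W=w_s(x):=c+x^2-2Mx^3+Q^2x^4 .
\]
We call $s$ a \emph{black hole of radius} $r_s\in(0,R)$ if $w_s(1/r_s)=0$ and $w_s>0$ on $[x_R,1/r_s)$. Its surface gravity is $\kappa_s=\frac12f'(r_s)\ge0$. It is \emph{extremal} if $\kappa_s=0$, that is, if
\begin{equation}\label{ext}
Q^2=r_s^2(1-\Lambda r_s^2),\qquad M=r_s(1-\tfrac23\Lambda r_s^2).
\end{equation}
For $\Lambda\le0$, every radius in $(0,R)$ occurs.

\begin{definition}
A history is a list $s_0=(0,0),s_1,\dots,s_N$, where $s_j=(M_j,Q_j)$ is a black hole of radius $r_j$ for $j\geq1$, and
\[
0<M_1<\dots<M_N,\qquad r_1<\dots<r_N,\qquad Q_j\ge0 .
\]
\end{definition}

\begin{lemma}\label{path}
For each $j\ge1$ there are $x_j^*>1/r_j$ and a polygonal path from $s_{j-1}$ to $s_j$ on each edge of which the increments satisfy
\begin{equation}\label{edge}
\Delta Q\ne0,\qquad \Delta M-xQ\,\Delta Q>0,
\end{equation}
for all $x\in[0,x_j^*]$ and all values $Q$ taken on that edge. Every state $s$ on the path has $w_s(x_R)>0$ and $Q\ge\min(Q_{j-1},Q_j)$.
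\end{lemma}
\begin{proof}
Since $w_{s_{j-1}}(1/r_j)>0=w_{s_j}(1/r_j)$, we have
\[
M_j-M_{j-1}>\tfrac12x_j^*(Q_j^2-Q_{j-1}^2)
\]
for some $x_j^*>1/r_j$. There are three cases.

If $Q_j<Q_{j-1}$, a single edge works. If $Q_j=Q_{j-1}$, raise the charge slightly and lower it again, using half of the mass increment each time. If $Q_j>Q_{j-1}$, divide $[Q_{j-1},Q_j]$ into small steps $\Delta Q$ with right endpoints $Q^{(i)}$. The sum $\sum_ix_j^*Q^{(i)}\Delta Q$ approximates $\frac12x_j^*(Q_j^2-Q_{j-1}^2)$, so the mass increment can be split into parts $\Delta M_i>x_j^*Q^{(i)}\Delta Q$.

By \eqref{edge}, $w_s(x_R)$ is nonincreasing along the path. Its final value is positive.
\end{proof}

\section{Data sets along a spacelike curve}

Fix a history, the paths of Lemma \ref{path}, waiting times $\tau_1,\dots,\tau_{N-1}>0$ and a time $\tau>\tau_0$. All choices in this section are independent of $q$, as is every constant $C$ below.

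Choose $\eta>0$ so small that \eqref{edge} persists for $x\ge-2\eta$, and that $w_s>0$ on $[x_R-2\eta,x_R]$ for all $s$ on the paths. In setting (II) require also $2\eta<x_R$. Put $x_-=x_R-\eta$. Choose $K$ with $K\tau_j>1/r_j$ for $1\le j<N$, and with $K>1+\frac12|w_s(x)|$ for all $s$ on the paths and all $x\in[x_R-2\eta,\max x_j^*]$. Let $\delta>0$ be any number so small that
\[
K\delta<\eta,\qquad \delta<\min(\tau_0,\tau-\tau_0),\qquad \frac1{r_j}+3K\delta<x_j^*,\qquad \frac1{r_{j+1}}+3K\delta<\frac1{r_j}.
\]
The $j$th \emph{transition} takes place in $[v_j^-,v_j^+]$, where
\begin{equation}\label{times}
v_1^-=0,\qquad v_j^+=v_j^-+\delta,\qquad v_{j+1}^-=v_j^++\tau_j.
\end{equation}

\begin{lemma}
There is a smooth curve $\Sigma=\{x=X(v)\}$ with $X'<0$, starting at $v=-\delta$ and ending on $x=x_-$, with the following properties.
\begin{enumerate}
\item $X(v)=1/r_j+2K\delta-K(v-v_j^-)$ on $[v_j^-,v_j^+]$.
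\item $X'=-K$ for $v\le0$ and for $v\ge v_N^+$.
\item $X'<-\frac12w_{s_j}(X)$ on $[v_j^+,v_{j+1}^-]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only (3) needs an argument. Prolong both neighbouring straight pieces into $[v_j^+,v_{j+1}^-]$. From a point of the later piece just before $v_{j+1}^-$, solve $x'=-\frac12w_{s_j}(x)-\sigma$ backwards. For $\sigma=0$ the solution stays below the equilibrium $1/r_j$, so it does so on this interval for small $\sigma>0$ as well. The earlier piece starts above $1/r_j$. Since $K\tau_j>1/r_j$, it meets this solution. The inequality in (3) is open and convex in $X'$, so the two corners can be rounded.
\end{proof}

Thus $\Sigma$ is spacelike, and it crosses the $j$th transition just inside the horizon of $s_j$. Let
\[
\mathcal D=\{v\ge-\delta,\ x_-\le x\le X(v)\}.
\]
Divide each transition interval into consecutive subintervals, one for each edge of its path. For an edge $[s_-,s_+]$ with subinterval $I=[v',v'']$, put $\xi=x-X(v)$ and
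\[
\Pi=\{v\in I,\ x_--X(v')\le\xi\le0\}.
\]
This parallelogram contains $\mathcal D\cap\{v\in I\}$, and $x_R-2\eta\le x\le x_j^*$ on it.

\begin{definition}[Pulse data]
A pulse from $s_-$ to $s_+$ is a smooth solution $(\tilde Z,\tilde h)$ of \eqref{rad} on $\Pi$ which satisfies \eqref{con} on $\Sigma$, equals $s_-$ near $v=v'$, and equals $s_+$ near $v=v''$. Its error is
\[
\mathcal E=(\tilde L+iq\tilde A)\tilde h-G(\tilde Z,\tilde h).
\]
\end{definition}

Given a pulse for each edge, we fill the rest of $\mathcal D$ with the states $s_j$. This gives a smooth approximate solution $(\tilde Z,\tilde h)$ on $\mathcal D$.

We avoid imposing a boundary condition by altering the transport equation beyond $\mathcal B$. Fix a smooth $\theta(x)\in[0,1]$ with $\theta=1$ for $x\ge x_R$ and $\theta=0$ near $x_-$. Put $L_\theta=\pa_v-\frac12\theta W\pa_x$, and consider
\begin{equation}\label{mod}
L_\theta(h-\tilde h)+L\tilde h+iqAh=G(Z,h).
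\end{equation}
For $x\ge x_R$ this is \eqref{tr}. For $v\le0$ we take $\tilde h=0$, so that it reads
\begin{equation}\label{mod0}
(L_\theta+iqA)h=G(Z,h).
\end{equation}

Finally, choose a coordinate $\zeta\in J=[0,\zeta_-]$ along the whole cone, from the center to $x=x_-$. We require that $\zeta=r$ for $r\le2r_*$, where $r_*$ is small, and that $x$ is a smooth function of $\zeta>0$ with $dx/d\zeta<0$. Let $\zeta_R$ correspond to $x_R$.

\begin{definition}[Centered data]
A solution of the radial equations is centered if $u:=q\,\pa_\zeta\psi$ is smooth in $(v,\zeta)$ up to $\zeta=0$, and $\psi,\beta,Q,A$ and $rU$ vanish at $r=0$. Such a solution is determined by $u$.
\end{definition}

\section{Smooth gluing and control theorems}

The first theorem joins two states by a pulse. The second corrects the pulses to an exact solution. The third connects what is left over to the vacuum.

\begin{theorem}\label{A}
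For each edge and all large $q$ there is a pulse with $\|\mathcal E\|_{C^1}\le\exp(-q^{2/3})$ and
\[
|\tilde\psi|+|\tilde h|+|(\tilde M,\tilde Q)-s(v)|+|\tilde\beta|+|\tilde A-x\tilde Q|\le C/q,\qquad |\tilde h_x|+|\tilde h_{xx}|\le C.
\]
Here $s(v)$ is a smooth parametrization of the edge that does not depend on $q$.
\end{theorem}

\begin{theorem}\label{B}
For large $q$, equations \eqref{rad} and \eqref{mod} have a smooth solution on $\mathcal D$ equal to $(\tilde Z,\tilde h)$ on $\Sigma$. The differences $z=Z-\tilde Z$ and $d=h-\tilde h$ satisfy
\[
|z|+|d|+|d_x|+|d_v|\le\exp(-\tfrac12q^{2/3}).
\]
They vanish for $v\ge v_N^+$. They also vanish in the past domains of dependence of $\Sigma\cap\{v\le0\}$ and of each $\Sigma\cap\{v_j^+\le v\le v_{j+1}^-\}$.
\end{theorem}

\begin{theorem}\label{Cthm}
Let $\tau'>\tau_0$ and $v_*\in\mathbb R$. There are $\delta_0,\delta_1>0$, independent of $q\ge1$, such that the following holds for every $u_*\in C^\infty(J)$ with $\|u_*\|_{C^1}\le\delta_0$.
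\begin{enumerate}
\item Equation \eqref{mod0} has a smooth centered solution on $[v_*-\tau',v_*]\times J$ with $u(v_*,\cdot)=u_*$. On this strip, and on any shorter one ending at $v_*$, it is the only one with $\|u\|_{C^1}\le\delta_1$.
\item There is a smooth centered solution of \eqref{rad}--\eqref{con} on $\{v\le v_*,\ r\le R\}$ which agrees with the first near $v=v_*$ and is the vacuum for $v\le v_*-\tau'$.
\end{enumerate}
Both solutions satisfy $\|u\|_{C^1}\le C\|u_*\|_{C^1}$.
\end{theorem}

\section{Proof of Theorem \ref{A}}

\paragraph{The leading order.} Put $\eps=1/q$ and $\omega=\Delta M/\Delta Q$. We look for
\[
\psi=\eps\Psi e^{-iq\omega v},\qquad h=\eps He^{-iq\omega v}.
\]
Fix a real function $\chi(v)$, compactly supported in the interior of $I$, with $\int\chi^2=1$. We take it of Gevrey class $5/4$, meaning $|\chi^{(l)}|\le C^{l+1}(l!)^{5/4}$. Such functions can be built from $\exp(-t^{-4})$. Define
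\[
(\hat M,\hat Q)=s(v):=s_-+(s_+-s_-)\int_{v'}^v\chi^2,\qquad k=\omega-x\hat Q,
\]
\[
\hat\Psi=\chi\sqrt{\Delta Q/k},\qquad \hat H=\hat\Psi_x .
\]
By \eqref{edge}, $k\Delta Q>0$ on $\Pi$, so these are well defined. They satisfy
\begin{equation}\label{lead}
\hat Q'=k\hat\Psi^2,\qquad \hat M'=\omega k\hat\Psi^2,\qquad 2k\hat H=\hat Q\hat\Psi .
\end{equation}
All estimates below remain uniform when $s_+$ is replaced by any point of a small closed disc around it.

\paragraph{Norms.} Let $n=\lceil q^{2/3}\rceil$ and $\lambda=q^{-1/4}$. In the coordinates $(v,\xi)$ set
\[
\|F\|_l=\sup_\Pi\sum_{|\alpha|\le l}\frac{\lambda^{|\alpha|}}{\alpha!}|\pa^\alpha F|,\qquad 0\le l\le n+2 .
\]
These norms have four properties, with constants independent of $l$ and $q$.
\begin{enumerate}
\item[(a)] $\|F_1F_2\|_l\le\|F_1\|_l\|F_2\|_l$, by the Leibniz rule.
\item[(b)] $\|\pa F\|_{l-1}\le(n+2)\lambda^{-1}\|F\|_l$.
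\item[(c)] Restriction to $\xi=0$ and the integrals $\int_0^\xi$ and $\int_{v'}^v$ are bounded operators. For an integral, the terms with no derivative in the integration variable contribute at most the length of the interval times $\|F\|_l$. The others contribute at most $\lambda\|F\|_l$.
\item[(d)] A fixed function of Gevrey class $5/4$ has bounded norm. Indeed, its term of index $\alpha$ is at most $C(C\lambda(n+2)^{1/4})^{|\alpha|}$, and $\lambda(n+2)^{1/4}=O(q^{-1/12})$.
\end{enumerate}
The Gevrey class is closed under products, derivatives, integrals and composition with analytic functions. Hence (d) applies to every explicit coefficient below.

\paragraph{Step 1: the radial equations and the constraints.} Let $H$ be smooth with $\|H-\hat H\|_l\le1$. On $\Sigma$ prescribe
\[
\Psi=\hat\Psi,\qquad \beta=0,\qquad A=Qx,
\]
and put $(M,Q)=s_-$ at $v=v'$. Then $\Psi=\hat\Psi|_\Sigma+\int_0^\xi H$.

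The tangent to $\Sigma$ is $V=\pa_v-K\pa_x$, and $L=V+(K-\frac W2)\pa_x$. On $\Sigma$ we therefore have
\[
e^{iq\omega v}p=-i(\omega-Qx)\hat\Psi+\eps\big(V\hat\Psi+(K-\tfrac W2)H\big).
\]
By \eqref{rad}, $M_x$, $Q_x$ and $\beta_x$ each carry a factor $\eps$. So, given \eqref{rad}, the constraints on $\Sigma$ are equivalent to
\[
VQ=(\omega-Qx)\hat\Psi^2+\eps\rho_1,\qquad VM=\omega(\omega-Qx)\hat\Psi^2+\eps\rho_2 .
\]
Write $(M,Q,\beta)=(\hat M,\hat Q,0)+\eps Y$. By \eqref{lead}, we must solve $\pa_xY=\rho_3$ on $\Pi$, together with
\[
VY_Q=-x\hat\Psi^2Y_Q+\rho_1,\qquad VY_M=-\omega x\hat\Psi^2Y_Q+\rho_2,\qquad Y_\beta=0\qquad\text{on }\Sigma .
\]
The $\rho_i$ are polynomials in $\eps,x,\nu x^{-2},M,Q$ and in $\Psi,V\hat\Psi,H$ and their conjugates. Every term contains a factor from the second group.

Using the integrating factor $\exp\int x\hat\Psi^2dv$, the problem takes the form $Y=\mathcal K(\rho)$. The operator $\mathcal K$ is linear, and bounded by (a), (c) and (d). The unknown enters $\rho$ only through $\eps Y$, so this is a contraction on a ball of fixed radius for large $q$. Its solution is bounded in $\|\cdot\|_l$ and is Lipschitz in $H$, uniformly in $l$ and $q$. It is smooth, because it solves ordinary differential equations with smooth coefficients. Finally,
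\[
A=(Qx)|_\Sigma+\int_0^\xi e^\beta Q .
\]
Thus $\eps^{-1}(A-x\hat Q)$ and $\eps^{-1}(e^\beta Q-\hat Q)$ are also bounded and Lipschitz in $H$.

\paragraph{Step 2: the transport equation.} Substituting in \eqref{tr} gives
\begin{equation}\label{err}
2ie^{iq\omega v}\mathcal E=2kH-\hat Q\Psi-\eps\mathcal R[H],
\end{equation}
where
\[
\mathcal R[H]=2\frac{A-x\hat Q}{\eps}H+\frac{e^\beta Q-\hat Q}{\eps}\Psi-2iLH+ie^\beta\big[x(2y-S)H-(S+\nu x^{-2})\Psi\big].
\]
The only derivative is in $LH$. By Step 1 and (b), $\mathcal R$ maps the ball $\|H-\hat H\|_l\le1$ to $\|\cdot\|_{l-1}$ with bound and Lipschitz constant $Cn/\lambda$.

The linear problem $2k\Psi_x-\hat Q\Psi=F$, $\Psi|_\Sigma=\hat\Psi$, has the solution
\[
\Psi=\hat\Psi+|k|^{-1/2}\int_0^\xi\frac{|k|^{1/2}F}{2k},\qquad H=\frac{F+\hat Q\Psi}{2k}=:\hat H+\mathcal K'F .
\]
The operator $\mathcal K'$ is bounded in each $\|\cdot\|_l$. Define
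\[
H^{(0)}=\hat H,\qquad H^{(i+1)}=\hat H+\eps\mathcal K'\mathcal R[H^{(i)}],\qquad 0\le i<n .
\]
Let $\mu=C\eps n/\lambda=O(q^{-1/12})$. Induction gives
\[
\|H^{(i)}-\hat H\|_{n+2-i}\le\mu,\qquad \|H^{(i+1)}-H^{(i)}\|_{n+1-i}\le\mu^{i+1}.
\]
Take $H=H^{(n)}$. The right side of \eqref{err} is then $\eps(\mathcal R[H^{(n-1)}]-\mathcal R[H^{(n)}])$, whose norm $\|\cdot\|_1$ is at most $\mu^{n+1}$. Therefore, for large $q$,
\[
\|\mathcal E\|_{C^1}\le Cq\mu^{n+1}\le\exp(-q^{2/3}).
\]
Also $\|H\|_2\le C$, which gives $|h_x|+|h_{xx}|\le C\eps\lambda^{-2}\le C$. The other bounds follow from Step 1.

\paragraph{Step 3: the final state.} Every iterate vanishes for $v$ outside the convex hull of $\operatorname{supp}\chi$, and so do $\Psi$ and the $\rho_i$. The result is thus exactly $s_-$ near $v'$, and exactly some state near $v''$.

Run the construction with $s_+$ replaced by a point $s$ of the small disc, and call the resulting final state $\Phi(s)$. The map $\Phi$ is continuous, and $\Phi(s)=s+O(\eps)$. For large $q$, the map $s\mapsto s_++s-\Phi(s)$ sends the disc into itself. Brouwer's theorem gives $s$ with $\Phi(s)=s_+$. Since $s=s_++O(\eps)$, the stated estimates hold for this pulse. \qed

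\section{Proof of Theorem \ref{B}}

The radial equations for $z$, together with
\begin{equation}\label{deq}
(L_\theta+iqA)d=G(Z,h)-G(\tilde Z,\tilde h)+\tfrac12(W-\tilde W)\tilde h_x-iq(A-\tilde A)\tilde h-\mathcal E ,
\end{equation}
form a diagonal quasilinear hyperbolic system with characteristic fields $\pa_x$ and $L_\theta$. We use the classical theory of such systems [LY85]. Smooth data on a noncharacteristic curve have a unique smooth local solution. It continues through a domain of determinacy for as long as its $C^1$ norm stays bounded.

Make the bootstrap assumption $|z|+|d|\le1/q$. Then $|\psi|+|h|\le C/q$, and $W$ is within $C/q$ of a function that does not depend on $q$. Set $t=(x-X(v))e^{-C_0v}$. We have
\[
\pa_xt=e^{-C_0v},\qquad L_\theta t=e^{-C_0v}\big(-\tfrac12\theta W-X'+C_0(X-x)\big).
\]
The quantity $-\frac12\theta W-X'$ has a positive lower bound near $\Sigma$, by the construction of $\Sigma$. For a large fixed $C_0$, both derivatives of $t$ therefore have a positive lower bound on $\mathcal D$. No characteristic crosses $x=x_-$ towards the future, since $\theta=0$ near that line. So every future directed characteristic stays in $\mathcal D$ until it reaches $\Sigma=\{t=0\}$. That is, $\mathcal D$ is a domain of determinacy.

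In \eqref{rad} the factor $q$ multiplies only $\Im(\bar\psi h)$, and
\[
q\,|\bar\psi h-\bar{\tilde\psi}\tilde h|\le C(|z|+|d|).
\]
It follows from \eqref{rad} and \eqref{deq} that
\[
|z_x|\le C(|z|+|d|),\qquad |(L_\theta+iqA)d|\le C(q|z|+|d|)+|\mathcal E|.
\]
As $A$ is real, the term $iqAd$ does not affect $|d|$. Let $\mathcal S(t)$ be the supremum of $\sqrt q|z|+|d|$ between the level $t$ and $\Sigma$. Integration along characteristics gives
\[
\mathcal S(t)\le C\sup|\mathcal E|+C\sqrt q\int_t^0\mathcal S,\qquad\text{hence}\qquad \mathcal S\le C\exp(C\sqrt q-q^{2/3}).
\]
This improves the bootstrap assumption.

Now differentiate \eqref{deq} in $x$. The coefficient of $h$ in $G$ is bounded, and so are $W_x$, $\tilde Z_x$, $\tilde h_x$ and $\tilde h_{xx}$. Thus
\[
|(L_\theta+iqA)d_x|\le C|d_x|+Cq(|z|+|d|)+|\mathcal E_x| .
\]
On $\Sigma$ we have $d=0$ and $L_\theta d=-\mathcal E$, so $|d_x|\le C|\mathcal E|$ there. Gronwall's inequality gives $|d_x|\le Cq\exp(C\sqrt q-q^{2/3})$. Equation \eqref{deq} gives the same bound for $d_v$. The derivative $z_v$ solves a linear equation in $x$ with bounded coefficients and source, so it is bounded too.

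The solution therefore exists on all of $\mathcal D$, with the stated estimate. In the regions listed in the theorem, $\mathcal E=0$ and the data vanish, so $z=d=0$ by uniqueness. \qed

\section{Proof of Theorem \ref{Cthm}}

\paragraph{The equation for $u$.} In this section we multiply $\phi,\psi,h,Q$ and $A$ by $q$, keeping their names. Then $u=\pa_\zeta\psi$, and $q$ appears only through a factor $\eps^2\le1$ in the gravitational source terms.

For $r\le2r_*$, write $\langle F\rangle_i(v,r)=\int_0^1\sigma^iF(v,\sigma r)\,d\sigma$ and $E=Q/r^2$. The centered solution of \eqref{r1} is
\begin{gather*}
\phi=\langle u\rangle_0,\qquad \beta=\eps^2\int_0^r\frac{|u-\phi|^2}{r'}dr',\qquad E=\langle\Im(\bar\phi u)\rangle_1,\qquad A=-\int_0^re^\beta E\,dr',\\
U=\langle B\rangle_0,\qquad B=e^\beta\big(1-r^2(\Lambda+\eps^2E^2+\eps^2m^2|\phi|^2)\big).
\end{gather*}
Equation \eqref{r2} reads
\[
2u_v+Uu_r=-\frac{(B-U)(u-\phi)}{r}-2iAu+re^\beta(m^2+iE)\phi .
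\]
For $r\ge r_*$ we continue $Z$ by the regular equations \eqref{rad}. On all of $J$, equation \eqref{mod0} then takes the form
\begin{equation}\label{ueq}
u_v+\theta a[u]\,u_\zeta=\mathcal N[u].
\end{equation}
Here $\mathcal N[0]=0$, $a[0]>0$ and $\int_0^{\zeta_R}d\zeta/a[0]=\tau_0$. The values of $a$ and $\mathcal N$ at $(v,\zeta)$ depend only on $u$ along $\{v\}\times[0,\zeta]$. Let $|u|_l(v,\zeta)$ be the maximum over this segment of all $(v,\zeta)$-derivatives of $u$ of order at most $l$.

\begin{lemma}\label{tame}
Let $\mathcal A=(a,\mathcal N)$. There is $\delta_1>0$ such that, whenever $|u|_1,|u'|_1\le\delta_1$, we have $a[u]\ge\frac12\min a[0]$ and
\begin{gather*}
|\mathcal A[u]-\mathcal A[0]|_1\le C|u|_1,\qquad |\mathcal A[u]-\mathcal A[u']|_0\le C|u-u'|_0,\\
|\mathcal A[u]|_l\le C_l(|u|_{l-1})\,(1+|u|_l)\qquad(l\ge2).
\end{gather*}
The constants are independent of $\eps\in(0,1]$.
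\end{lemma}
\begin{proof}
Such estimates are preserved by averages, integrals, products and composition with smooth functions. They are also preserved by solving \eqref{rad} on the compact interval $\zeta\ge r_*$, near the vacuum solution. The only other operation is $(F_1,F_2)\mapsto F_1F_2/r$, applied to functions that vanish at $r=0$.

For such a function write $F=rF^\flat$, where $F^\flat=\langle F_r\rangle_0$. Then $|\pa^\alpha F^\flat|\le|F|_{|\alpha|+1}$. Differentiating $F=rF^\flat$ gives also $|r\pa^\alpha F^\flat|\le C_\alpha|F|_{|\alpha|}$. The Leibniz rule for $rF_1^\flat F_2^\flat$ now yields
\[
|F_1F_2/r|_0\le|F_1|_0|F_2|_1,\qquad |F_1F_2/r|_l\le C_l\sum_{i=1}^l|F_1|_i|F_2|_{l+1-i}\quad(l\ge1).
\]
The first inequality gives the Lipschitz estimate. The second gives the other two, since for $l\geq2$ it is linear in the highest norms.
\end{proof}

\paragraph{Two initial value problems.} We solve \eqref{ueq} in two ways.
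\begin{itemize}
\item \emph{Backwards}, on $[v_*-\tau',v_*]\times J$, with $u$ given at $v=v_*$. Put $\sigma=v_*-v$.
\item \emph{Sideways}, on $(-\infty,v_*]\times[0,\zeta_R]$, with $u$ given at $\zeta=0$ and zero there for $v\le v_*-\tau'$. Put $\sigma=\zeta$.
\end{itemize}
In both problems $\sigma$ is a regular parameter along characteristics, and each characteristic reaches $\sigma=0$ without leaving the domain. In the first problem this uses $\theta=0$ near $\zeta_-$. Moreover, $\sigma$ is largest at the outer end of each segment $\{v\}\times[0,\zeta]$.

Let the data be smooth, with small $C^1$ norm $\gamma$. Starting from $u^0=0$, solve the linear equations
\[
u^{i+1}_v+\theta a[u^i]u^{i+1}_\zeta=\mathcal N[u^i]
\]
with these data. Let $P_l^i(\sigma)$ be the $C^l$ norm of $u^i$ on the part of the domain up to $\sigma$. Differentiate the equation and integrate along characteristics. The transversal derivatives at $\sigma=0$ are read off from the equation. Lemma \ref{tame} gives
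\[
P_1^{i+1}(\sigma)\le C\gamma+C\int_0^\sigma(P_1^{i+1}+P_1^i).
\]
By induction, $P_1^i\le C\gamma e^{C'\sigma}\le\delta_1$ if $\gamma$ is small. Once $P_{l-1}^i$ is bounded uniformly in $i$, the same argument gives
\[
P_l^{i+1}(\sigma)\le C_l+C_l\int_0^\sigma(P_l^{i+1}+P_l^i).
\]
So every $C^l$ norm is bounded uniformly in $i$, with no further smallness.

The difference $u^{i+1}-u^i$ has zero data, and it solves a transport equation whose source is at most $C|u^i-u^{i-1}|_0$. The iterates therefore converge uniformly, and hence in every $C^l$. The same estimate for differences proves uniqueness. In the sideways problem, every iterate vanishes for $v\le v_*-\tau'$.

\paragraph{Matching.} The backward solution $u^{\rm b}$ with data $u_*$ proves part 1.

Choose $\tau''\in(\tau_0,\tau')$ and a smooth cutoff $\chi_1(v)$, equal to $1$ for $v\ge v_*-\tau''$ and to $0$ near $(-\infty,v_*-\tau']$. Let $u^{\rm s}$ be the sideways solution with central data $\chi_1(v)u^{\rm b}(v,0)$. It is the vacuum for $v\le v_*-\tau'$.

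If $\delta_0$ is small, the characteristic of $u^{\rm b}$ from $(v_*-\tau'',0)$ reaches $\zeta_R$ before the time $v_*$, because $\tau''>\tau_0$. Consider the region of $\{\zeta\le\zeta_R\}$ between this curve and $v=v_*$. With each of its points, it contains the segment to the center and the past characteristic of $u^{\rm b}$. In this region the two solutions satisfy the same equation and have the same central data. The sideways estimate for differences shows that they agree there.

Finally, $Q=O(r^2)$, $\psi=O(r)$ and $\varpi=O(r^3)$ at the center, and these functions are smooth in $(v,r)$. Both sides of each equation in \eqref{r3} thus tend to zero as $r\to0$. By Lemma \ref{prop}, $u^{\rm s}$ satisfies the constraints. This proves part 2. \qed

\section{Tracing the counterexample back to the vacuum}\label{glue}

Take $q$ large and let $(Z,h)$ be the solution of Theorem \ref{B}. Given \eqref{rad}, the constraints on $\Sigma$ involve only the values of $(Z,h)$ on $\Sigma$. They hold there, so Lemma \ref{prop} shows that we have a solution of \eqref{sys} on $\mathcal D\cap\{x\ge x_R\}$. We extend it in two directions.

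\paragraph{Across $\Sigma$.} For $-\delta\le v<0$ the solution is the vacuum near $\Sigma$. We extend it by the vacuum up to the center.

For $j\geq1$, put $v_{N+1}^-=\infty$ and consider $v_j^+<v<v_{j+1}^-$. There the solution is $s_j$ near $\Sigma$, and for $j=N$ it is $s_N$ throughout. We extend it by $s_j$ to all points with $0<r\le R$ that lie outside the outgoing null curve of $s_j$ issuing from $(v_j^+,X(v_j^+))$. Since $X(v_j^+)>1/r_j$, that curve lies strictly inside the horizon of $s_j$.

\paragraph{To the past.} On $-\delta\le v<0$ we now have a centered solution of \eqref{mod0}, with
\[
\|u\|_{C^1}\le Cq\exp(-\tfrac12q^{2/3}).
\]
Apply Theorem \ref{Cthm} with $v_*=-\delta/2$ and $\tau'=\tau-\delta/2$. By uniqueness, the solution of part 1 is our solution on $-\delta\le v\le v_*$. The solution of part 2 therefore agrees with ours near $v=v_*$. We use it for all $v\le v_*$. It is the vacuum for $v\le-\tau$.

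\medskip
Let $\mathcal M$ be the part with $r\le R$ of the union of these regions, with its future boundary removed. It contains $\{v<0\}$ and all of $\mathcal B$. Past directed radial null curves stay in $\mathcal M$ until they meet $\mathcal B$ or the center, so $\mathcal M$ contains the causal past of each of its points. The solution is smooth at the center by Appendix A. In setting (I), it has the boundary behavior described in Appendix B.

\section{The third law of black hole thermodynamics}

\begin{theorem}\label{main}
In setting {\rm(I)} or {\rm(II)}, fix a history $s_0,\dots,s_N$, waiting times $\tau_1,\dots,\tau_{N-1}>0$ and $\tau>\tau_0$. For every sufficiently small $\delta>0$, define $v_j^\pm$ by \eqref{times}. Then for all sufficiently large $q$ there is a $C^\infty$ spherically symmetric solution $(\mathcal M,g,A,\phi)$ of \eqref{sys} with the following properties.
\begin{enumerate}
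\item It has a regular center and a timelike boundary $\mathcal B\cong\mathbb R\times S^2$, and it contains the whole causal past of $\mathcal B$. It has no antitrapped spheres of symmetry.
\item For $v\le-\tau$ it is exactly the vacuum, from the center to $\mathcal B$.
\item The source $\psi|_{\mathcal B}$ is smooth and supported in $[-\tau,v_N^+]$. It is at most $C/q$ during the transitions and at most $C\exp(-\frac12q^{2/3})$ at all other times.
\item For $1\le j<N$, the solution is exactly $s_j$ in a neighbourhood of $\{r=r_j,\ v_j^+<v<v_{j+1}^-\}$. On each of these cones, $r=r_j$ is the outermost marginally trapped sphere. If $\kappa_{s_j}>0$, the neighbourhood contains trapped spheres.
\item For $v\ge v_N^+$ and $r_N\le r\le R$, the solution is exactly $s_N$.
\item The event horizon $\pa J^-(\mathcal B)$ is a single outgoing cone from the center, equal to $\{r=r_N\}$ for $v\ge v_N^+$. It encloses the horizons in item 4. No sphere of symmetry in $J^-(\mathcal B)$ is trapped or marginally trapped.
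\item The null energy condition holds. If $m^2\ge0$, so does the dominant energy condition. If $m^2<0$ and $Q_1,\dots,Q_N>0$, the weak energy condition holds on $\{v\ge v_1^+,\ r\le R'\}$, for any finite $R'\leq R$ fixed before $q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the solution of Section \ref{glue}. Items 2, 3 and 5 follow from its construction and the estimates of Section 5. On $\mathcal B$ we have $W>0$, by Lemma \ref{path} and the same estimates, so $\mathcal B$ is timelike. The radius decreases along the future null field $\pa_x$, so there are no antitrapped spheres. This proves item 1.

For item 4, let $x=\Gamma_j(v)$ be the outgoing null curve of $s_j$ that ends at $(v_{j+1}^-,X(v_{j+1}^-))$. It does not depend on $q$, and it satisfies $\Gamma_j<1/r_j$. For $v_j^+<v<v_{j+1}^-$, the solution is exactly $s_j$ wherever $x\ge\Gamma_j$, and this region contains a neighbourhood of the horizon. On the compact set $x_R\le x\le\Gamma_j(v)$, the function $w_{s_j}$ has a positive lower bound and $W-w_{s_j}$ is exponentially small. Hence $Lr>0$ for all $r>r_j$. If $\kappa_{s_j}>0$, then $Lr<0$ just inside $r_j$.

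For item 6, follow the outgoing null curve $\{r=r_N,\ v\ge v_N^+\}$ to the past. It cannot meet $\mathcal B$, where $W>0$. While $-\delta\le v\le v_N^+$ it stays strictly to the past of $\Sigma$. In particular it lies outside each $\Gamma_j$. For earlier times it moves inwards with speed bounded below, so it reaches the center. Every outgoing null curve outside it reaches $\mathcal B$, and no causal curve crosses it outwards. It is therefore the event horizon. By Raychaudhuri's equation, $Lr\le0$ persists to the future along outgoing null curves. A curve on which this occurs cannot reach $\mathcal B$, which proves the last claim of item 6.

The first two claims of item 7 are standard properties of $T_{\mu\nu}$. For a unit timelike vector, the Maxwell field contributes at least $Q^2/(2r^4)$ to the energy density, and the scalar field at least $\frac12m^2|\phi|^2$. So the weak energy condition holds wherever $Q^2x^2\ge|m^2||\psi|^2$. For $v\ge v_1^+$ we have $Q\ge\min_{j\geq1}Q_j-C/q$ and $|\psi|\le C/q$, which gives the last claim.
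\end{proof}

\begin{corollary}
Let $\Lambda<0$, $m^2=2\Lambda/3$ and $r_+,\tau_1>0$. For all large $q$ there is a smooth solution, with a compactly supported source on the conformal boundary, which is exactly $AdS_4$ at early times. It then has an exactly Schwarzschild--AdS apparent horizon for advanced time $\tau_1$. After a further finite time, its exterior is exactly extremal Reissner--Nordstr\"om--AdS of radius $r_+$.

With a wall at finite radius, the same holds for the massless field, any $\Lambda$, and any extremal black hole in the sense of Section 3 with $Q>0$.
\end{corollary}
\begin{proof}
Take $N=2$, with $s_2$ given by \eqref{ext} and $s_1=(M_1,0)$ for small $M_1$.
\end{proof}

Thus the operational form of the third law fails. In setting (I) one may instead take $s_1$ slightly charged. By item 7, Israel's energy condition then holds near the horizon throughout the passage from $s_1$ to $s_2$. For $\Lambda\le0$ one may also alternate Schwarzschild and extremal states of increasing size, so that the surface gravity of one black hole vanishes any finite number of times.

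The Cauchy data sought in [Mar24] come out as a by-product, with $k=\infty$.

\begin{corollary}
Let $\Lambda\le0$ and $m=0$, and fix a history. For large $q$ there are smooth Cauchy data on $\mathbb R^3$ which lie outside the event horizon, contain no trapped or antitrapped spheres of symmetry, and are those of $s_N$ outside a compact set. Their future, continued by $s_N$ near infinity, satisfies items 4 and 5 of Theorem \ref{main}.
\end{corollary}
\begin{proof}
Use setting (II), and extend the solution by $s_N$ to $\{r>R,\ v>v_N^+\}$. Outgoing null curves close enough to the event horizon, and outside it, start at the center and reach $v=v_N^++1$ with $r<R$. Between two of them choose a spacelike curve from the center to $v=v_N^++1$. Near the center let it be a level set of the time $t$ of Appendix A. Continue it to infinity in the exact region. Items 1 and 6 show that the induced data have the required properties.
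\end{proof}

The source acts, very weakly, for about one crossing time before the first pulse is sent. In doing so it prepares the outgoing wave that later cancels the backscattering of the pulses. For this reason the intermediate states are asserted to be exact only near their horizons. We do not know whether one can start instead from a black hole whose entire exterior is exactly stationary.

\section*{Appendix A: regularity at the center}

A centered solution is smooth in $(v,r)$ up to $r=0$. We show that it is smooth on the four-dimensional manifold.

Define $t$ near the center by $(\pa_v+U\pa_r)t=0$ and $t|_{r=0}=v$. In the coordinates $(t,r)$,
\[
g=-e^{2b}f\,dt^2+f^{-1}dr^2+r^2g_{S^2}.
\]
Change gauge so that the potential is $A_t\,dt$. The functions $\phi,f,b,A_t$ and $E=Q/r^2$ are smooth up to $r=0$, where $f=1$ and $E=0$. With $\pi_\phi=D_t\phi/(e^bf)$, equations \eqref{sys} give
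\begin{gather*}
b_r=r(|\phi_r|^2+|\pi_\phi|^2),\qquad (rf)_r=1-r^2\big(\Lambda+E^2+m^2|\phi|^2+f|\phi_r|^2+f|\pi_\phi|^2\big),\\
(r^2E)_r=-qr^2\Im(\bar\phi\,\pi_\phi),\qquad \pa_rA_t=-e^bE,\qquad r^{-2}(r^2e^bf\phi_r)_r=D_t\pi_\phi+m^2e^b\phi .
\end{gather*}
For $l\ge1$, these equations express the $l$th Taylor coefficient in $r$ of each unknown through lower coefficients and their $t$-derivatives. The Taylor series are therefore determined by the central values.

The equations are invariant under $(r,E)\mapsto(-r,-E)$, which fixes the central values. So the series of $\phi,f,b$ and $A_t$ are even. By Whitney's theorem [Whi43], these are smooth functions of $(t,r^2)$. Since $f=1+O(r^2)$, the metric, the potential and the scalar field are smooth in Cartesian coordinates.

\section*{Appendix B: the conformal boundary}

In setting (I), all components of $(Z,h)$ are smooth up to $x=0$. Hence
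\[
x^2g=-e^\beta dv\,(W\,dv+2dx)+g_{S^2}
\]
is a smooth Lorentzian metric up to $\mathcal B$, and $|dx|^2=-\Lambda/3$ on $\mathcal B$. The induced metric is $-ce^{2\beta}dv^2+g_{S^2}$, which is the Einstein cylinder after a reparametrization of $v$. A gauge transformation depending only on $v$ makes the potential vanish on $\mathcal B$. The scalar field is thus the only field being driven.

We have $\phi=r^{-1}\psi|_{\mathcal B}+O(r^{-2})$, so $\psi|_{\mathcal B}$ is the usual Dirichlet source. Where it vanishes, the field satisfies the reflecting boundary condition. The mass $m^2=2\Lambda/3$ lies above the Breitenlohner--Freedman bound $3\Lambda/4$. For other masses the terms $\nu x^{-2}$ are singular at $x=0$, and for those we have proved the theorem only with a wall of finite, arbitrary radius.

\section*{References}
\begin{enumerate}\small
\item {[BCH73]} J. M. Bardeen, B. Carter and S. W. Hawking. ``The four laws of black hole mechanics''. Comm. Math. Phys. 31 (1973), 161--170.
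\item {[BV70]} W. B. Bonnor and P. C. Vaidya. ``Spherically symmetric radiation of charge in Einstein--Maxwell theory''. Gen. Rel. Grav. 1 (1970), 127--130.
\item {[CGRS26]} J. R. V. Crump, M. Gadioux, H. S. Reall and J. E. Santos. ``Violation of the third law of black hole mechanics in vacuum gravity''. arXiv:2601.20955.
\item {[Chr86]} D. Christodoulou. ``The problem of a self-gravitating scalar field''. Comm. Math. Phys. 105 (1986), 337--361.
\item {[Cir69]} M. Cirin\`a. ``Boundary controllability of nonlinear hyperbolic systems''. SIAM J. Control 7 (1969), 198--212.
\item {[Czi26]} S. Czimek. ``Characteristic gluing to extremal Kerr horizons and the third law of black hole thermodynamics in vacuum''. arXiv:2610.35836.
\item {[GRS25]} M. Gadioux, H. S. Reall and J. E. Santos. ``Formation of extremal Reissner--Nordstr\"om black holes: insights from numerics''. arXiv:2512.10008.
\item {[HW13]} G. Holzegel and C. Warnick. ``The Einstein--Klein--Gordon--AdS system for general boundary conditions''. arXiv:1312.5332.
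\item {[Isr86]} W. Israel. ``Third law of black-hole dynamics: a formulation and proof''. Phys. Rev. Lett. 57 (1986), 397--399.
\item {[Kom13]} J. Kommemi. ``The global structure of spherically symmetric charged scalar field spacetimes''. Comm. Math. Phys. 323 (2013), 35--106.
\item {[KU22]} C. Kehle and R. Unger. ``Gravitational collapse to extremal black holes and the third law of black hole thermodynamics''. arXiv:2211.15742.
\item {[KU24]} C. Kehle and R. Unger. ``Extremal black hole formation as a critical phenomenon''. arXiv:2402.10190.
\item {[Lee26]} J. Lee. ``A sharp threshold for extremal characteristic gluing''. arXiv:2612.41294.
\item {[Li10]} T. Li. \emph{Controllability and Observability for Quasilinear Hyperbolic Systems}. AIMS, 2010.
\item {[LoY26]} D. A. Lowe and J. Yang. ``Gravitational memory from AdS states in the flat-space limit''. arXiv:2610.41247.
\item {[LY85]} T. Li and W. Yu. \emph{Boundary Value Problems for Quasilinear Hyperbolic Systems}. Duke University Mathematics Series V, 1985.
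\item {[Mar24]} R. Marin. ``$C^k$-regular extremal black holes in maximally-symmetric spacetime and the third law of black hole thermodynamics''. arXiv:2411.17938.
\item {[MRS26]} A. M. McSharry, H. S. Reall and J. E. Santos. ``The BTZ black hole, the Third Law and gravitational collapse''. arXiv:2609.25218.
\item {[Nei84]} A. I. Neishtadt. ``The separation of motions in systems with rapidly rotating phase''. J. Appl. Math. Mech. 48 (1984), 133--139.
\item {[Ori91]} A. Ori. ``Charged null fluid and the weak energy condition''. Class. Quantum Grav. 8 (1991), 1559--1575.
\item {[Rea24]} H. S. Reall. ``Third law of black hole mechanics for supersymmetric black holes and a quasilocal mass-charge inequality''. arXiv:2410.11956.
\item {[Tap26]} M. Tapia del Moral. ``Gravitational collapse to extremal black holes with $\Lambda>0$: counterexamples to the third law without charge''. arXiv:2611.34542.
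\item {[Whi43]} H. Whitney. ``Differentiable even functions''. Duke Math. J. 10 (1943), 159--160.
\end{enumerate}

\end{document}
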